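\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\boA}{{\mathbb A}}
\newcommand{\boB}{{\mathbb B}}
\newcommand{\boM}{{\mathbb M}}
\newcommand{\boP}{{\mathbb P}}
\newcommand{\boR}{{\mathbb R}}
\newcommand{\boT}{{\mathbb T}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\pw}{{\mathcal P}}
\newcommand{\uu}{{\mathfrak u}}
\newcommand{\rr}{{\mathfrak r}}
\newcommand{\res}{\!\upharpoonright\!}

\begin{document}

\begin{center}
{\large\bf An Ultrafilter with Few Generators\\ on the First Mahlo Cardinal}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

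\bigskip

\begin{quote}
\centerline{Abstract}

\small
Let $\uu(\kappa)$ be the least size of a base of a uniform ultrafilter on
$\kappa$. Kunen's problem at $\kappa$ asks whether $\uu(\kappa)<2^\kappa$ is
possible. The known models in which this holds at a strongly inaccessible
$\kappa$ make $\kappa$ measurable. In \S 2 we start from a supercompact
cardinal and build a model where the first Mahlo cardinal $\kappa$ satisfies
$\uu(\kappa)=\kappa^+<2^\kappa$, as witnessed by a weakly normal ultrafilter.
Thus Kunen's problem has a positive answer at a strongly inaccessible cardinal
which is not even weakly compact. In \S 3 we prove in ZFC that, for weakly
normal ultrafilters, no smaller strongly inaccessible cardinal will do.
\end{quote}

\section{On Notation and Small Joins}

Jin and Shelah \cite{JS} build an ultrafilter on $\kappa$ in two steps. They
first collect the sets which are forced to belong to a generic ultrafilter, and
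obtain a filter $\D$ whose quotient $\pw(\kappa)/\D$ is a prescribed Boolean
algebra. They then choose an ultrafilter on the quotient which cuts every
maximal antichain down to fewer than $\kappa$ elements. Their aim is to bound
the size of an ultrapower of $\omega$. We use the same two steps to bound the
number of generators of the ultrafilter. This section treats the second step.

The words \emph{inaccessible} and \emph{Mahlo} are always meant in the strong
sense. Let $\kappa$ be regular and uncountable. We write $A\subseteq^*B$ when
$A\smallsetminus B$ is bounded in $\kappa$. The \emph{character} $\chi(\F)$ of
an ultrafilter $\F$ is the least size of a base of $\F$, and $\uu(\kappa)$ is
the least character of a uniform ultrafilter on $\kappa$. A set $X$
\emph{splits} $Y$ if $Y\cap X$ and $Y\smallsetminus X$ are both unbounded. The
reaping number $\rr(\kappa)$ is the least size of a family of unbounded subsets
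of $\kappa$ whose members are not all split by a single set. Clearly
$\rr(\kappa)\leqslant\uu(\kappa)$.

Let $\F$ be a uniform ultrafilter on $\kappa$. A function $f:\kappa\to\kappa$
is \emph{bounded modulo} $\F$ if it is bounded on a member of $\F$. We call
$\F$ \emph{weakly normal} if every regressive function is bounded modulo $\F$.
A weakly normal ultrafilter contains every club $C$, for otherwise
$\alpha\mapsto\sup(C\cap\alpha)$ would be a counterexample. We call $f$ a
\emph{least function} for $\F$ if $f$ is unbounded modulo $\F$ and every
function below $f$ modulo $\F$ is bounded modulo $\F$. In that case the image
$f_*\F=\{A:f^{-1}[A]\in\F\}$ is weakly normal, and
$\chi(f_*\F)\leqslant\chi(\F)$.

In forcing, $q\leqslant p$ means that $q$ is stronger. A poset is
$\gamma$-strategically closed if the second player has a winning strategy in
the usual game of length $\gamma+1$. Such a poset adds no $\gamma$-sequences of
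ordinals. For the standard facts on iterations and on lifting embeddings we
refer to \cite{Cummings}.

The first lemma isolates an argument from the proof of \cite[Theorem 2.5]{JS}.
Ultrafilters of this kind go back to Laver \cite{Laver2} and Huberich
\cite{Huberich}.

\begin{Lemma}\label{joins}
Let $\kappa$ be inaccessible, and let $\boB$ be a complete Boolean algebra with
a dense set $T$ of nonzero elements, $|T|\leqslant\kappa$. Then $\boB$ has an
ultrafilter $\E$ such that every dense $S\subseteq T$ has a subset $Z$ with
$|Z|<\kappa$ and $\bigvee Z\in\E$.
\end{Lemma}

\noindent{\bf Proof:}\quad Write $T$ as the union of a continuous increasing
chain of nonempty sets $T_\delta$, $\delta<\kappa$, each of size $<\kappa$.
Call $Z\subseteq T_\delta$ \emph{$\delta$-dense} if every member of $T_\delta$
lies above a member of $Z$. Suppose that
$\delta_0\leqslant\dots\leqslant\delta_n$ and that $Z_k$ is $\delta_k$-dense.
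We can choose $t_0\geqslant\dots\geqslant t_n$ with $t_k\in Z_k$, and then
$t_n\leqslant\bigvee Z_k$ for all $k$. So some ultrafilter $\E$ contains
$\bigvee Z$ for every $\delta<\kappa$ and every $\delta$-dense $Z$. If
$S\subseteq T$ is dense, then $S\cap T_\delta$ is $\delta$-dense for a club of
$\delta$.\quad $\Box$

\begin{Lemma}\label{pullback}
Let $\kappa,\boB,T,\E$ be as in Lemma \ref{joins}, and let
$\lambda\geqslant\kappa$. Suppose that $h:\pw(\kappa)\to\boB$ is a Boolean
homomorphism such that
\begin{enumerate}
\item[(a)] $h$ sends bounded sets to $0$, and unions of fewer than $\kappa$
sets to joins;
\item[(b)] $\bigvee_{\beta<\kappa}h(f^{-1}\{\beta\})=1$ for every regressive $f$;
\item[(c)] every $t\in T$ is $h(A_t)$ for some $A_t\subseteq\kappa$;
\item[(d)] the filter $\D=\{A:h(A)=1\}$ has a base of size at most $\lambda$.
\end{enumerate}
Then $\F=h^{-1}[\E]$ is a weakly normal ultrafilter and
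$\chi(\F)\leqslant\lambda$.
\end{Lemma}

\noindent{\bf Proof:}\quad By (a), $\F$ is a uniform ultrafilter. For
$Z\subseteq T$ of size $<\kappa$ put $A_Z=\bigcup_{t\in Z}A_t$, so that
$h(A_Z)=\bigvee Z$.

Let $A\in\F$. The members of $T$ which are below $h(A)$ or disjoint from it
form a dense set. Take $Z$ for this set from Lemma \ref{joins}, and let
$Z'=\{t\in Z:t\leqslant h(A)\}$. The join of $Z\smallsetminus Z'$ is disjoint
from $h(A)$, so it is not in $\E$. Hence $\bigvee Z'\in\E$ and $A_{Z'}\in\F$.
Since $h(A_{Z'})\leqslant h(A)$, the set $A\cup(\kappa\smallsetminus A_{Z'})$
belongs to $\D$ and contains a member $X$ of the base in (d). Then
\[X\cap A_{Z'}\in\F\quad\mbox{and}\quad X\cap A_{Z'}\subseteq A.\]
There are at most $\lambda\cdot\kappa^{<\kappa}=\lambda$ sets of this form.

If $f$ is regressive, then by (b) the members of $T$ which lie below some
$h(f^{-1}\{\beta\})$ form a dense set. Take $Z$ for it from Lemma \ref{joins}.
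As $|Z|<\kappa$, there is $\gamma<\kappa$ with
$\bigvee Z\leqslant h(f^{-1}[\gamma])$. Thus $f^{-1}[\gamma]\in\F$.\quad $\Box$

\begin{Remark}
{\rm The filter $\D$ is $\kappa$-complete, although $\F$ need not be countably
complete. This will let us shrink a base of $\D$ by ${<}\kappa$-closed forcing
at a cardinal which carries no $\kappa$-complete uniform ultrafilter. The
lemma shows that the passage from $\D$ to $\F$ costs only $\kappa$ further
generators.}
\end{Remark}

\section{The Ultrafilter Number of the First Mahlo Cardinal}

Kunen showed that $\uu(\omega)<2^\omega$ is consistent, and asked about the
same inequality at $\omega_1$. Following Benhamou, Moore and Serafin
\cite{BMS}, we call the question for a given $\kappa$ \emph{Kunen's problem at}
$\kappa$. Carlson, in unpublished work reported in \cite{BMS}, answered it
positively at a supercompact cardinal. The published models of this kind
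\cite{GS,BT,BFFM} use an iteration of D\v{z}amonja and Shelah \cite{DS}, which
diagonalizes normal measures one after another. Raghavan and Shelah \cite{RS}
obtained positive answers at $2^{\aleph_0}$ and at $\aleph_{\omega+1}$. They
start with an indecomposable ultrafilter and blow up the power set of a
smaller cardinal, so their $\kappa$ is not a strong limit. Ben-Neria and Garti
\cite{BG} lowered the large cardinal hypothesis needed for the weaker
inequality $\rr(\kappa)<2^\kappa$ at an inaccessible $\kappa$.

To our knowledge, every earlier model of $\uu(\kappa)<2^\kappa$ with $\kappa$
inaccessible has a measure on $\kappa$. This leaves the following case of
Kunen's problem.

\begin{Question}\label{question}
Can $\uu(\kappa)<2^\kappa$ hold at an inaccessible cardinal $\kappa$ which is
not measurable? If so, how small can $\kappa$ be?
\end{Question}

\begin{Theorem}\label{main}
Suppose that $\kappa$ is supercompact, $\kappa<\lambda\leqslant\theta$,
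$\lambda$ is regular, $\theta^\kappa=\theta$, and the interval
$(\kappa,\theta]$ contains no Mahlo cardinal. Then there is a forcing
extension, preserving all cardinals $\geqslant\kappa$, in which
\begin{enumerate}
\item $\kappa$ is the first Mahlo cardinal;
\item $2^\kappa=\theta$;
\item $\rr(\kappa)=\uu(\kappa)=\lambda$, and some weakly normal ultrafilter on
$\kappa$ has character $\lambda$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
{\rm The hypotheses hold for $\lambda=\kappa^+$ and $\theta=(2^\kappa)^+$. The
first Mahlo cardinal is not weakly compact, so the first part of Question
\ref{question} has a positive answer, relative to a supercompact cardinal. We
return to the second part in \S 3.}
\end{Remark}

We fix $\kappa,\lambda,\theta$ as in the theorem, and put
$\eta=\beth_\omega(\theta)$. There is no Mahlo cardinal in $(\kappa,\eta]$. By
Laver \cite{Laver1} there is $\ell:\kappa\to V_\kappa$ with the following
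property. For every $x\in H(\eta^+)$ there is an elementary $j:V\to M$ with
critical point $\kappa$ such that $j(\kappa)>\eta$, ${}^\eta M\subseteq M$ and
$j(\ell)(\kappa)=x$.

For an inaccessible $\alpha$, let $\boT_\alpha$ consist of the closed bounded
subsets of $\alpha$ which contain no inaccessible cardinal, ordered by
end-extension. It has size $\alpha$ and adds a club in $\alpha$. It is
$\gamma$-strategically closed for every $\gamma<\alpha$. Indeed, once the
conditions reach above $\gamma$, the supremum of a strictly increasing sequence
of limit length $\leqslant\gamma$ is singular and can be put on top. A
${<}\alpha$-closed forcing does not change $\boT_\alpha$.

Let $\boP=\boP_\kappa$ be the Easton support iteration which acts only at the
cardinals $\alpha<\kappa$ that are Mahlo in $V$. Suppose that $\ell(\alpha)$ is
a $\boP_\alpha$-name for a ${<}\alpha$-closed poset, and has rank below the
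next Mahlo cardinal. Then at stage $\alpha$ we force with
$\ell(\alpha)\times\boT_\alpha$. At the other Mahlo stages we force with
$\boT_\alpha$ alone. In both cases $\boT_\alpha$ is computed in
$V^{\boP_\alpha}$.

The usual analysis of such iterations applies. If $\alpha\leqslant\kappa$ is
Mahlo in $V$, then $\boP_\alpha$ is $\alpha$-c.c.\ and has size at most
$\alpha$. For $\alpha<\kappa$, the part of the iteration after stage $\alpha$
is $\gamma$-strategically closed for every $\gamma$ below the next Mahlo
cardinal. It follows that each Mahlo $\alpha\leqslant\kappa$ is inaccessible in
$V^{\boP_\alpha}$, so the definition makes sense.

Let $G\subseteq\boP$ be generic, let $W=V[G]$, and let $C_\alpha$ be the club
added by $\boT_\alpha$. Because of these clubs, no $\alpha<\kappa$ is Mahlo in
$W$ or in any extension of $W$. In $W$ we still have $\theta^\kappa=\theta$.
Let $\boT$ be $\boT_\kappa$ as computed in $W$, and for $t\in\boT$ put
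\[A_t=\{\alpha<\kappa:\alpha\mbox{ is Mahlo in $V$ and $t$ is an initial
segment of }C_\alpha\}.\]
The final model will not contain a generic for $\boT$. Instead, the completion
of $\boT$ will play the role of $\boB$ in Lemma \ref{pullback}.

Next we describe the forcing at $\kappa$. Let $\D$ be a proper
$\kappa$-complete filter on $\kappa$ which contains the cobounded sets. The
Mathias forcing $\boM(\D)$ consists of the pairs $(s,A)$ where $s$ is a bounded
subset of $\kappa$, $A\in\D$, and $A$ lies entirely above $s$. We let
$(s',A')\leqslant(s,A)$ if $s\subseteq s'$, $s'\smallsetminus s\subseteq A$ and
$A'\subseteq A$. This poset is ${<}\kappa$-directed closed, and conditions with
the same stem $s$ are compatible. The union $X$ of the stems in a generic
filter is unbounded, and $X\subseteq^*A$ for all $A\in\D$. If $\D$ is the
cobounded filter, then $X$ splits every unbounded set of the ground model.

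In $W$, a \emph{plan} is a sequence $\langle\dot\D_\beta:\beta<\alpha\rangle$,
with $\alpha<\theta^+$, of names for such filters. Here $\dot\D_\beta$ is a
name in the ${<}\kappa$-support iteration $\boR_\beta$ of the posets
$\boM(\dot\D_\gamma)$, $\gamma<\beta$. The iteration $\boR_\alpha$ is
${<}\kappa$-directed closed. It has a dense set of conditions whose
coordinates have the form $(\check s,\dot A)$, with $\dot A$ a nice name. The
$\Delta$-system lemma applied to these conditions gives the $\kappa^+$-c.c. By
induction, this dense set has size at most $\theta$, and there are at most
$\theta$ nice names for subsets of $\kappa$. We therefore take all plans to lie
in $H(\theta^+)$.

Let $\boA$ be the set of plans, ordered by end-extension. Descending sequences
in $\boA$ of length at most $\theta$ have lower bounds. A generic for $\boA$
gives a sequence $F$ of length $\theta^+$, and so a $\kappa^+$-c.c.\ iteration
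$\boR=\bigcup_{\alpha<\theta^+}\boR_\alpha$. If $H\subseteq\boR$ is generic, we
write $H_\alpha$ for $H\cap\boR_\alpha$, $\D_\alpha$ for the filter used at
stage $\alpha$, and $X_\alpha$ for the set added there. Every subset of
$\kappa$ in $W[F][H]$ lies in some $W[H_\alpha]$.

The idea of choosing the iterands generically, and then cutting the iteration
off at a suitable point, is taken from \cite{DS}, as presented in \cite{BT}. In
the next lemma the ultrafilter exists only after forcing with $\boT$.

\begin{Lemma}\label{key}
Let $(F*H)\times K$ be generic over $W$ for $(\boA*\dot\boR)\times\boT$. Then
$W[F][H][K]$ contains an ultrafilter $\U$ on the algebra
$\pw(\kappa)\cap W[F][H]$ such that
\begin{enumerate}
\item $\U$ contains all clubs of $W[F][H]$ and the set of inaccessible
cardinals below $\kappa$;
\item $\U$ is $\kappa$-complete and normal with respect to sequences and
functions in $W[F][H]$;
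\item for $t\in\boT$, $A_t\in\U$ if and only if $t\in K$;
\item for $\alpha<\theta^+$, if $\D_\alpha\subseteq\U$ then $X_\alpha\in\U$.
\end{enumerate}
\end{Lemma}

\noindent{\bf Proof:}\quad In $V$ choose $j:V\to M$ as above, so that
$j(\ell)(\kappa)$ is a $\boP$-name for $\boA*\dot\boR$. There is no Mahlo
cardinal of $M$ in $(\kappa,\eta]$. Hence $j(\boP)$ begins with $\boP$, forces
with $(\boA*\dot\boR)\times\boT$ at stage $\kappa$, and has an
$\eta$-strategically closed tail.

Put $V_1=W[F][H][K]$ and $M_1=M[G][F][H][K]$. The forcing leading from $V$ to
$V_1$ has size $<\eta$, so $M_1$ is closed under $\eta$-sequences in $V_1$.
Thus the tail is $\eta$-strategically closed in $V_1$ too. Let $G'$ be generic
for it over $V_1$, and let $M^*=M_1[G']$. Then $j$ extends to $j:W\to M^*$, and
$M^*$ is closed under $\eta$-sequences in $V_1[G']$.

Each $F\res\alpha$ belongs to $W$, so $j(F\res\alpha)$ is defined. By closure,
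the union of these sequences over $\alpha<\theta^+$ belongs to $M^*$. It
determines in $M^*$ a ${<}j(\kappa)$-support iteration $\boR^*$, whose initial
segment of length $j(\alpha)$ is $j(\boR_\alpha)$. This iteration is
${<}j(\kappa)$-closed in $M^*$, so it adds no $\eta$-sequences to $V_1[G']$.

Let $\N_\alpha$ be the set of nice $\boR_\alpha$-names $\dot A$ with
$\dot A^{H_\alpha}\in\D_\alpha$. It has size at most $\theta$. The restriction
of $j$ to these names and to the conditions in $H$ belongs to $M^*$, again by
closure.

\medskip

{\bf Claim \ref{key}.1.}\quad There is $q\in\boR^*$ such that
$q\leqslant j(p)$ for all $p\in H$, and such that for each $\alpha<\theta^+$,
$q$ forces: if $\kappa\in j(\dot A)$ for all $\dot A\in\N_\alpha$, then
$\kappa\in j(\dot X_\alpha)$.

\medskip

Proof of Claim \ref{key}.1:\quad The support of $q$ will be $j''\theta^+$,
which has size $<j(\kappa)$ in $M^*$. We define $q(j(\alpha))$ by recursion on
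$\alpha$, making sure that $q\res j(\alpha)\leqslant j(p)$ for all
$p\in H_\alpha$. This property passes to limits, since $j(p)$ has support
$j''\mathrm{supp}(p)$.

Suppose that $q\res j(\alpha)$ has been defined. For each $\dot A\in\N_\alpha$
it forces
\[j(\dot A)\in j(\dot\D_\alpha)\quad\mbox{and}\quad
j(\dot A)\cap\kappa=\dot A^{H_\alpha}.\]
As $j(\dot\D_\alpha)$ is forced to be $j(\kappa)$-complete, $q\res j(\alpha)$
also forces that the set
\[\dot B=\bigcap\{j(\dot A):\dot A\in\N_\alpha\}\smallsetminus(\kappa+1)\]
belongs to $j(\dot\D_\alpha)$. Let $q(j(\alpha))$ be a name for
\[\left\{\begin{array}{ll}
(X_\alpha\cup\{\kappa\},\dot B)&\mbox{if $\kappa\in j(\dot A)$ for all
$\dot A\in\N_\alpha$,}\\
(X_\alpha,\dot B)&\mbox{otherwise.}
\end{array}\right.\]
Consider $p\in H$ with $p(\alpha)=(\check s,\dot A)$. Then
$\dot A\in\N_\alpha$, $s$ is an initial segment of $X_\alpha$, and
$X_\alpha\smallsetminus s\subseteq\dot A^{H_\alpha}$. In either case,
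therefore, $q\res j(\alpha)$ forces
$q(j(\alpha))\leqslant(\check s,j(\dot A))=j(p)(j(\alpha))$. Conditions $p$ of
this form are dense, so the recursion goes on. The last assertion of the claim
is built into the definition.\quad $\Box$(Claim \ref{key}.1)

\medskip

Let $H^*\subseteq\boR^*$ be generic over $V_1[G']$ with $q\in H^*$. Then $j$
extends to embeddings $W[H_\alpha]\to M^*[H^*_{j(\alpha)}]$ for
$\alpha<\theta^+$, and these agree with one another. Define
\[\U=\{A\in\pw(\kappa)\cap W[F][H]:\kappa\in j(A)\}.\]
This is a subset of a set of size at most $\eta$ in $V_1$. Neither $G'$ nor
$H^*$ adds such a subset, so $\U\in V_1$.

A function on $\kappa$ into $\kappa$, or a sequence of at most $\kappa$ subsets
of $\kappa$, which lies in $W[F][H]$ already lies in some $W[H_\alpha]$. So (2)
and the statement about clubs follow from the fact that $\kappa$ is the
critical point. None of the forcing after $G$ adds sequences of ordinals of
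length $<\kappa$. Hence $\kappa$ is inaccessible in each
$M^*[H^*_{j(\alpha)}]$, which completes (1). The club added at stage $\kappa$
of $j(\boP)$ is $\bigcup K$, and this gives (3). Finally, (4) follows from the
claim.\quad $\Box$

\bigskip

\noindent{\bf Proof of Theorem \ref{main}:}\quad In $W$, fix a name $\dot\U$
which is forced by the trivial condition to be as in Lemma \ref{key}. We shall
find a plan along which $\dot\U$ is decided and diagonalized $\lambda$ times.

\medskip

{\bf Claim \ref{main}.1.}\quad Every plan of length $\beta$ has an extension
$F'$, of some length $\gamma$, for which there is an
$(\boR_\gamma\times\boT)$-name $\dot\V\in W$ such that $F'$ forces
$\dot\V=\dot\U\cap W[H_\beta]$.

\medskip

Proof of Claim \ref{main}.1:\quad Let $F$ be generic and extend the given plan.
In $W[F]$ the poset $\boR\times\boT$ is $\kappa^+$-c.c., because
$|\boT|=\kappa$. For each nice $\boR_\beta$-name $\dot A$ for a subset of
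$\kappa$, choose a maximal antichain of conditions which decide whether
$\dot A\in\dot\U$, and record the decisions. There are at most $\theta$ such
names. So all the antichains lie in a single $\boR_\gamma\times\boT$ with
$\gamma<\theta^+$, and the whole record belongs to $W$. It determines $\dot\V$.
After increasing $\gamma$ we may assume that $F'=F\res\gamma$ forces the record
to be correct.\quad $\Box$(Claim \ref{main}.1)

\medskip

For $F'$ and $\dot\V$ as in the claim, let $\dot\D$ be an $\boR_\gamma$-name
for the filter generated by
\[\{A\in\pw(\kappa)\cap W[H_\beta]:\ \Vdash_{\boT}A\in\dot\V\}.\]
This set is defined in $W[H_\gamma]$, and the definition is absolute to
$W[F][H]$ for any $F$ extending $F'$. By Lemma \ref{key}, it contains the
cobounded sets and does not contain $\emptyset$. It is closed under
intersections of fewer than $\kappa$ members, since such sequences of members
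lie in $W[H_\beta]$. Any condition of $\boR_\gamma$ can be combined with $F'$,
so these facts are forced by $\boR_\gamma$. Thus $F'$ followed by $\dot\D$ is
a plan. Moreover, this plan forces $\D_\gamma\subseteq\dot\U$, and hence
$X_\gamma\in\dot\U$ by Lemma \ref{key}(4).

We now build in $W$ an increasing continuous sequence of plans $F_i$,
$i\leqslant\lambda$, and denote the length of $F_i$ by $\alpha_i$. The plan
$F_0$ uses the cobounded filter $\theta$ times. Given $F_i$, apply Claim
\ref{main}.1 to get $F'_i$, of length $\gamma_i$, and $\dot\V_i$. Append the
filter just described, and then append the cobounded filter. The result is
$F_{i+1}$. Since $\lambda\leqslant\theta$, all the lengths stay below
$\theta^+$.

Let $F*H$ be generic with $F$ extending $F_\lambda$. Our final model is
\[W'=W[H_{\alpha_\lambda}].\]
It is an extension of $W$ by a ${<}\kappa$-closed, $\kappa^+$-c.c.\ poset with
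a dense set of size $\theta$, whose first $\theta$ stages add distinct subsets
of $\kappa$. So $\kappa$ is inaccessible in $W'$, cardinals $\geqslant\kappa$
are preserved, and $2^\kappa=\theta$. As $\lambda$ is regular and larger than
$\kappa$, every subset of $\kappa$ in $W'$ lies in $W[H_{\alpha_i}]$ for some
$i<\lambda$.

Let $\boB$ be the completion of $\boT$ in $W'$. We identify $t\in\boT$ with the
corresponding element of $\boB$. For $A\in\pw(\kappa)\cap W[H_{\alpha_i}]$ let
\[h(A)=[\![A\in\dot\V_i]\!]_{\boB}.\]

\medskip

{\bf Claim \ref{main}.2.}\quad The map $h$ is well defined, belongs to $W'$,
and satisfies (a)--(d) of Lemma \ref{pullback}. It sends every club, and the
set of inaccessible cardinals below $\kappa$, to $1$.

\medskip

Proof of Claim \ref{main}.2:\quad The algebra $\boB$ embeds into the completion
of $\boT$ in $W[F][H]$, and the embedding preserves all joins of sets in $W'$.
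It sends $[\![A\in\dot\V_i]\!]$ to $[\![A\in\dot\U]\!]$. So $h(A)$ does not
depend on $i$, and $h$ is a homomorphism. It belongs to $W'$ because
$\langle\dot\V_i:i<\lambda\rangle\in W$. Parts (1) and (2) of Lemma \ref{key}
give (a), (b) and the last sentence of the claim. Part (3) gives $h(A_t)=t$,
which is (c).

We saw that $X_{\gamma_i}$ is forced to be in $\dot\U$. Hence
$h(X_{\gamma_i}\smallsetminus\beta)=1$ for all $i<\lambda$ and $\beta<\kappa$.
Conversely, suppose $h(A)=1$, and choose $i$ with $A\in W[H_{\alpha_i}]$. Then
$A\in\D_{\gamma_i}$, so $X_{\gamma_i}\subseteq^*A$. The sets
$X_{\gamma_i}\smallsetminus\beta$ therefore form a base as in (d).
\quad $\Box$(Claim \ref{main}.2)

\medskip

By the claim, every club of $W'$ contains an inaccessible cardinal. So $\kappa$
is Mahlo in $W'$, and we have already seen that no smaller cardinal is. By
Lemmas \ref{joins} and \ref{pullback}, applied in $W'$, there is a weakly
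normal ultrafilter on $\kappa$ of character at most $\lambda$.

Finally, any family of fewer than $\lambda$ unbounded subsets of $\kappa$ is
contained in some $W[H_{\alpha_i}]$. The set $X_{\gamma_i+1}$ is generic for
the cobounded filter, so it splits every member of the family. Hence
$\lambda\leqslant\rr(\kappa)\leqslant\uu(\kappa)\leqslant\lambda$, and our
ultrafilter has character exactly $\lambda$.\quad $\Box$

\section{Inaccessible Cardinals Which Are Not Mahlo}

In this section we work in ZFC. We show that the first Mahlo cardinal is the
least inaccessible cardinal at which a weakly normal ultrafilter can have
character below the maximum.

Let $\nu<\kappa$ be infinite. An ultrafilter $\F$ on $\kappa$ is
\emph{$(\nu^+,\kappa)$-regular} if there are $Y_i\in\F$, $i<\kappa$, such that
each $\xi<\kappa$ belongs to $Y_i$ for at most $\nu$ indices $i$. The next
lemma is a diagonalization in the style of Sierpi\'nski's colorings, with
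regularity taking the place of the continuum hypothesis.

\begin{Lemma}\label{regular}
Let $\kappa$ be inaccessible, let $\nu<\kappa$ be infinite, and let $\F$ be a
$(\nu^+,\kappa)$-regular ultrafilter on $\kappa$. Then $\chi(\F)=2^\kappa$.
\end{Lemma}

\noindent{\bf Proof:}\quad Call $B$ a \emph{sample} if, for some
$\delta<\kappa$, it is a subset of ${}^\delta2$ of size $\nu^+$ and
$|\{b\res\beta:b\in B\}|\leqslant\nu$ for all $\beta<\delta$. There are at most
$\kappa$ samples, so we may list them as $B_i$, $i<\kappa$. If
$S\subseteq{}^\kappa2$ has size $\nu^+$, then $\{x\res\delta:x\in S\}$ is a
sample, where $\delta<\kappa$ is least such that this set has size $\nu^+$.

Let $\langle Y_i:i<\kappa\rangle$ witness regularity, and put
$s(\xi)=\{i:\xi\in Y_i\}$.

\medskip

{\bf Claim \ref{regular}.1.}\quad For each $\xi<\kappa$ there are pairwise
incomparable sequences $b^0_{\xi,i},b^1_{\xi,i}$, $i\in s(\xi)$, with
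$b^0_{\xi,i},b^1_{\xi,i}\in B_i$.

\medskip

Proof of Claim \ref{regular}.1:\quad For $i\in s(\xi)$, delete from $B_i$ each
sequence which is a proper initial segment of a member of some $B_k$ with
$k\in s(\xi)$. By the definition of a sample, each $k$ causes at most $\nu$
deletions. Since $|s(\xi)|\leqslant\nu$, there remain $\nu^+$ members of $B_i$.
So we can choose two of the remaining members for each $i\in s(\xi)$, with all
the choices distinct. No chosen sequence is a proper initial segment of
another.\quad $\Box$(Claim \ref{regular}.1)

\medskip

For $x\in{}^\kappa2$ define
\[O_x=\{\xi<\kappa:b^1_{\xi,i}\subseteq x\mbox{ for some }i\in s(\xi)\}.\]
Fix $X\in\F$ and $S\subseteq{}^\kappa2$ of size $\nu^+$. Choose $i$ such that
$B_i$ consists of initial segments of members of $S$, and choose
$\xi\in X\cap Y_i$. Let $x_0,x_1\in S$ extend $b^0_{\xi,i}$ and $b^1_{\xi,i}$
respectively. Then $\xi\in O_{x_1}$, while $\xi\notin O_{x_0}$ by
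incomparability.

It follows that $X\subseteq O_x$ for at most $\nu$ many $x$, and that
$X\cap O_x=\emptyset$ for at most $\nu$ many $x$. For every $x$, a base of $\F$
must have a member which is contained in $O_x$ or disjoint from it. Hence every
base has size $2^\kappa$.\quad $\Box$

\begin{Theorem}\label{sharp}
Let $\kappa$ be inaccessible, and let $\F$ be a uniform ultrafilter on $\kappa$
with $\chi(\F)<2^\kappa$. If $\F$ is weakly normal, or more generally has a
least function, then $\kappa$ is Mahlo.
\end{Theorem}

\noindent{\bf Proof:}\quad Passing to the image under a least function, we may
assume that $\F$ is weakly normal. Suppose that $\kappa$ is not Mahlo. Since
$\F$ contains every club, it concentrates on singular cardinals.

We derive regularity by the familiar argument of Ketonen and Kanamori (see
\cite{Kanamori}). The cofinality function is regressive on the singular
cardinals. So there are an infinite $\nu<\kappa$ and $Y\in\F$ such that each
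$\alpha\in Y$ has a cofinal subset $L_\alpha$ of size at most $\nu$. For
$\gamma<\kappa$, the function $\alpha\mapsto\min(L_\alpha\smallsetminus\gamma)$
is regressive on $Y\smallsetminus(\gamma+1)$, and so is bounded modulo $\F$. By
recursion we obtain pairwise disjoint intervals $I_i\subseteq\kappa$,
$i<\kappa$, such that
\[Y_i=\{\alpha\in Y:L_\alpha\cap I_i\neq\emptyset\}\in\F.\]
Each $\alpha$ lies in at most $\nu$ of these sets. By Lemma \ref{regular},
$\chi(\F)=2^\kappa$, a contradiction.\quad $\Box$

\begin{Remark}
{\rm Theorems \ref{main} and \ref{sharp} answer the second part of Question
\ref{question} exactly for ultrafilters with a least function. This class
includes all the ultrafilters given by Lemma \ref{pullback}, and all countably
complete uniform ultrafilters. We have not excluded an ultrafilter of small
character, without a least function, on an inaccessible cardinal which is not
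Mahlo. By Kanamori \cite{Kanamori} it would be $(\omega,\mu)$-regular for every
$\mu<\kappa$, while by Lemma \ref{regular} it could not be
$(\nu^+,\kappa)$-regular for any infinite $\nu<\kappa$.}
\end{Remark}

\end{document}
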